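\documentclass[11pt,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{mathtools,amssymb,mathrsfs,enumitem}
\usepackage[colorlinks=true]{hyperref}
\usepackage[nameinlink,noabbrev,capitalise]{cleveref}

\setlist[enumerate,1]{label=\textup{(\roman*)},leftmargin=2.2em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cX}{\mathscr X}
\newcommand{\Gm}{\mathbf G_{\mathrm m}}
\newcommand{\Dual}[1]{\mathbf D(#1)}
\newcommand{\red}{\mathrm{red}}
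\newcommand{\sh}{\mathrm{sh}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Neron}{N\'{e}ron}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\id}{id}

\title[Contractions of abelian schemes and purity]
{Contractions of abelian schemes and purity\\ for proper flat group schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $S$ be a normal integral excellent scheme and $A$ an abelian variety over
its function field. We prove a \Neron--Ogg--Shafarevich criterion with no
hypothesis on the dimension or the residue characteristics of $S$: the Tate
modules of $A$ are unramified if and only if $A$ has a pointed normal
projective model which, after a modification of the base, is universally
homeomorphic to an abelian scheme. This model is unique and functorial.

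Over a regular surface the model is a flat group scheme. We deduce that proper
flat commutative group schemes extend uniquely across points of codimension
two, and that abelian schemes also extend to smooth proper commutative group
stacks. This is a form of Grothendieck's purity theorem which survives the
counterexamples in positive and mixed characteristic. Flatness can fail over
regular threefolds and over normal surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $S$ be a normal integral excellent scheme with function field $K$, and let
$A$ be an abelian variety over $K$. We call $A$ \emph{unramified over $S$} if,
for each $s\in S$, there is a prime $\ell\neq\operatorname{char}k(s)$ such that
all $\ell$-power torsion points of $A$ are rational over
\[
  K_s^{\sh}:=\Frac(\cO_{S,s}^{\sh}).
\]
If $\dim S=1$, the \Neron--Ogg--Shafarevich criterion says that $A$ is
unramified exactly when it extends to an abelian scheme \cite{SerreTate}.
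Grothendieck proved this in every dimension when all residue characteristics
are zero. He deduced a purity theorem: if $S$ is also regular, then abelian
schemes extend uniquely from any open subset which is \emph{big}, meaning that
its complement has codimension at least two \cite[\S4]{Grothendieck}.

Both statements fail in residue characteristic $p$, already over regular
surfaces. This leaves the problem of finding the models whose existence is
detected by the Tate module, and a class of group schemes containing the
abelian schemes for which purity holds. We solve the first problem in all
dimensions and the second for surfaces. We begin with purity.

\begin{theorem}\label{thm:intro-purity}
Let $S$ be a regular integral excellent scheme of dimension two and let
$U\subset S$ be a big open subset. Restriction from $S$ to $U$ is an
equivalence between the categories of proper flat commutative group schemes.
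In particular, every abelian scheme over $U$ extends uniquely to a proper flat
group scheme over $S$.
\end{theorem}

Earlier work concerns extensions which are again abelian schemes, and must
therefore restrict the base or the family. Purity in mixed characteristic was
asserted in \cite[Chapter~V, Corollary~6.8]{FaltingsChai} and disproved by
Raynaud, Ogus, and Gabber \cite[\S6]{deJongOort}. Vasiu raised the general
question of which moduli problems satisfy purity \cite[Question~1.1]{Vasiu}.
Vasiu and Zink proved it for abelian schemes over a regular local ring of mixed
characteristic with $p\notin\mathfrak m^p$, and in some further cases, and gave
new counterexamples \cite[Theorem~3, Corollary~4, and Theorem~28]{VasiuZink}.
Gabber and Vasiu studied the analogue for $p$-divisible groups
\cite{GabberVasiu}, and Gatine has descended the counterexamples to smooth
schemes over $p$-adic rings of ramification index at least $p$ \cite{Gatine}.
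Over a normal base, an abelian scheme extends across a closed subset of
characteristic $p$ once its $p$-divisible group is known to extend
\cite[Corollary~6.8]{KrishnamoorthyPal}. For finite flat group schemes,
\cref{thm:intro-purity} is classical; see \cite{MoretBaillyPurity} and
\cite[Chapter~V, \S6]{FaltingsChai}.

The difficulty is that an unramified abelian variety may acquire good reduction
only on a modification $S'\to S$. Along a fibre of this modification the
abelian varieties can vary in moduli, as they do in Moret-Bailly's pencils
\cite{MoretBaillyPencils}. Our main construction contracts each such family
onto a single fibre, which is allowed to be nonreduced.

\begin{theorem}\label{thm:intro-criterion}
Let $S$ be a normal integral excellent scheme and $A$ an abelian variety over
its function field. The following are equivalent:
\begin{enumerate}
\item $A$ is unramified over $S$;
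\item $A$ has a normal integral proper model $P\to S$, to which the origin
extends as a section, with the following property. There is a proper
birational $S'\to S$, with $S'$ normal and integral, such that $A$ extends to
an abelian scheme $\cA/S'$ and the identity of $A$ extends to a finite
universal homeomorphism of $S'$-schemes
\[
  u\colon\cA\longrightarrow P\times_SS'.
\]
\end{enumerate}
The model $P$ is unique, projective over $S$, and functorial in $A$.
\end{theorem}

We call $P$ the \emph{topologically abelian model} of $A$. It is an abelian
scheme near every point of residue characteristic zero, so the theorem contains
Grothendieck's criterion for excellent bases. In characteristic $p$, the
perfection of $P$ is a group scheme over the perfection of $S$. Wherever $P$ is
flat it is itself a group scheme, and over a regular base it is flat outside
codimension three. For surfaces this gives the following criterion.

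\begin{theorem}\label{thm:intro-surface}
Let $S$ be a regular integral excellent scheme of dimension two. For an abelian
variety $A$ over its function field, the following are equivalent:
\begin{enumerate}
\item $A$ has good reduction at every point of codimension one;
\item $A$ is unramified over $S$;
\item $A$ is the generic fibre of a proper flat $S$-group scheme.
\end{enumerate}
If they hold, exactly one group scheme as in \textup{(iii)} is normal. It is
projective, and it is the normalization of all the others.
\end{theorem}

Group schemes as in (iii) are called quasiabelian
\cite{FakhruddinSrinivas}. Dhillon and Nasserden described them over Dedekind
schemes, where the normal ones are abelian, and proved that the dual of a proper
flat commutative group scheme is proper \cite{DhillonNasserden}. We use their
finite quotient maps to pass from \cref{thm:intro-surface} to
\cref{thm:intro-purity}. Their duality theorem lets us replace the nonreduced
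fibres by smooth stacks.

\begin{theorem}\label{thm:intro-stack}
Let $S$ and $U$ be as in \cref{thm:intro-purity}. Every abelian scheme over $U$
extends functorially to a smooth proper algebraic commutative group stack over
$S$ with finite diagonal.
\end{theorem}

To prove \cref{thm:intro-criterion}, we take a symmetric relatively ample line
bundle $\cL$ on $\cA/S'$. Over each reduced geometric fibre of $S'\to S$, the
family $\cA$ has a purely inseparable isogeny onto a constant abelian scheme,
and a power of $\cL$ comes from this constant quotient. The theorems of
Cascini--Tanaka and Witaszek \cite{CasciniTanaka,Witaszek} then show that $\cL$
is semiample over $S$, and $P$ is the associated contraction. No Dieudonn\'e
theory is needed.

\Cref{sec:background} states the results we quote. The contraction is
constructed in \cref{sec:models}, and its group law is studied in
\cref{sec:group-law}. The theorems on surfaces are proved in \cref{sec:purity}.
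\Cref{sec:applications} treats the \Neron{} property and Albanese varieties,
and \cref{sec:arithmetic} bounds the nonreducedness in mixed characteristic.
The examples in \cref{sec:examples} show that \cref{thm:intro-purity} needs
both regularity and dimension two.

\section{Group schemes and good reduction}\label{sec:background}

Base schemes are noetherian, apart from the perfections in
\cref{prop:group-law}. Group schemes are commutative; for a proper flat group
scheme with abelian generic fibre this is automatic, by density. Geometric
points have algebraically closed residue fields. An isogeny is
\emph{infinitesimal} if every fibre of its kernel has a single point.

\subsection{Proper flat group schemes}

\begin{lemma}\label{lem:depth}
Let $T$ be normal and integral, let $U\subset T$ be big, and let $X$ be flat and
of finite type over $T$. If $j\colon X_U\to X$ is the inclusion, then
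$\cO_X=j_*\cO_{X_U}$. If $X_U$ is normal, so is $X$.
\end{lemma}

\begin{proof}
By flatness, the local rings of $X$ outside $X_U$ have depth at least two. This
gives the first assertion, and Serre's criterion gives the second.
\end{proof}

\begin{lemma}\label{lem:standard}
\leavevmode
\begin{enumerate}
\item A proper group scheme $G$ over a field has a largest abelian subvariety
$G_{\ab}$, and $G/G_{\ab}$ is finite. Hence $[m]_G$ factors through $G_{\ab}$
for some $m\geq1$, and $G[n]$ is finite for every $n\geq1$.
\item If $N$ is a proper flat group scheme over $T$ and $\ell$ is invertible on
$T$, then $N[\ell^n]$ is finite \'etale over $T$.
\item Let $\rho$ be a homomorphism from a proper flat group scheme to an abelian
scheme of the same relative dimension. If $\Ker(\rho)$ has finite fibres, then
$\rho$ is finite and faithfully flat.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), see \cite[Expos\'e~VI$_B$, \S12]{SGA3}. Part (ii) holds because
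$[\ell]_N$ is \'etale \cite[\S4]{FakhruddinSrinivas}. In (iii), $\rho$ is proper
and quasi-finite. On a geometric fibre it is a surjective homomorphism to a
reduced group scheme, so it is flat. The fibrewise criterion shows that $\rho$
is flat.
\end{proof}

\subsection{Abelian schemes and polarizations}

Over a normal integral base, a homomorphism between the generic fibres of two
abelian schemes extends uniquely
\cite[Chapter~I, Proposition~2.7]{FaltingsChai}, and a polarization extends to
a polarization \cite[Chapter~XI]{Raynaud}. Homomorphisms between two projective
abelian schemes are parametrized by a separated unramified scheme, locally of
finite type over the base; this follows from the theory of Hilbert schemes and
rigidity \cite[Corollary~6.2]{GIT}. Rigidity also shows that a homomorphism
between constant abelian schemes, over a connected scheme of finite type over an
algebraically closed field, is constant.

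For a polarization $\lambda$ of an abelian scheme with Poincar\'e bundle
$\mathscr P$, put
\[
  \cL_\lambda:=(\id,\lambda)^*\mathscr P.
\]
This line bundle is relatively ample and is trivial along the zero section. For
an isogeny $r$ and an integer $n\geq1$, we have
\begin{equation}\label{eq:pullback}
  r^*\cL_\lambda\simeq\cL_{r^\vee\lambda r},
  \qquad
  [n]^*\cL_\lambda\simeq\cL_\lambda^{\otimes n^2}.
\end{equation}

\subsection{Quasiabelian models and duals}

The dual of a group scheme $N$ is the group stack
$\Dual N=\mathcal Hom(N,\mathrm B\Gm)$. Its formation commutes with base change,
and for an abelian scheme it is the dual abelian scheme. If
$0\to E\to N\to B\to0$ is exact, with $E$ finite flat and $B$ abelian, then
\begin{equation}\label{eq:quotient}
  \Dual N\simeq[B^\vee/E^{\mathrm D}],
\end{equation}
where $E^{\mathrm D}$ is the Cartier dual \cite[Lemma~3.9]{Brochard}.

\begin{theorem}[Dhillon--Nasserden]\label{thm:DN}
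\leavevmode
\begin{enumerate}
\item Let $N$ be a proper flat group scheme over a connected Dedekind scheme,
with abelian generic fibre. The \Neron{} model $\cA$ of the generic fibre is an
abelian scheme, the generic identity extends to a finite homomorphism
$\cA\to N$, and there is a finite faithfully flat homomorphism $N\to\cA^\vee$.
\item The dual of a proper flat group scheme over any base is algebraic, proper,
flat, and finitely presented, with finite diagonal.
\end{enumerate}
\end{theorem}

\begin{proof}
See \cite[Proposition~3.4 and Theorem~8.1]{DhillonNasserden} for (i), and
\cite[Theorem~1.4]{DhillonNasserden} for (ii). Algebraicity, flatness, and
finite presentation in (ii) are due to Brochard \cite[Theorem~3.14]{Brochard}.
\end{proof}

\subsection{Witaszek's semiampleness theorem}

A line bundle $\cL$ on a proper $S$-scheme $h\colon X\to S$ is \emph{semiample
over $S$} if $h^*h_*\cL^{\otimes m}\to\cL^{\otimes m}$ is surjective for some
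$m\geq1$.

\begin{theorem}\label{thm:semiample}
Let $X$ be proper over an excellent scheme $S$, and let $\cL$ be a line bundle
on $X$. Suppose that $\cL|_{X_{\mathbf Q}}$ is semiample over $S_{\mathbf Q}$,
and that $\cL|_{X_s}$ is semiample for every $s\in S$ of positive residue
characteristic. Then $\cL$ is semiample over $S$.
\end{theorem}

\begin{proof}
This is \cite[Theorem~1.2]{Witaszek}. The case of characteristic $p$ is
\cite[Theorem~1.1]{CasciniTanaka}.
\end{proof}

\section{Topologically abelian models over a normal base}\label{sec:models}

Throughout this section and the next, $S$ is a normal integral excellent scheme
with function field $K$, and $A$ is an abelian variety of dimension $g$ over
$K$. We fix a polarization $\lambda$ of $A$.

\begin{definition}\label{def:model}
An \emph{adapted modification} is a proper birational morphism
$\pi\colon S'\to S$, with $S'$ normal and integral, such that $A$ extends to an
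abelian scheme $f\colon\cA\to S'$. We write $e$ for its zero section.

A \emph{topologically abelian model} of $A$ is a normal integral proper
$S$-scheme $P$ with generic fibre $A$, such that the origin extends to a section
of $P$ and the following holds. For some adapted modification, the identity of
$A$ extends to an $S$-morphism $c\colon\cA\to P$, and
$u=(c,f)\colon\cA\to P\times_SS'$ is a finite universal homeomorphism.
\end{definition}

The last condition persists when $S'$ is replaced by an adapted modification
dominating it. We may therefore use one modification for finitely many models.
Since $u$ is proper, the condition is equivalent to bijectivity of $u$ on
$k$-points for every algebraically closed field $k$.

\subsection{The exceptional fibres}

\begin{lemma}\label{lem:torsion}
Let $\pi$ be an adapted modification, let $\bar s$ be a geometric point over
$s\in S$, and put $Z=(S'_{\bar s})_{\red}$. Then $Z$ is connected. For a prime
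$\ell\neq\operatorname{char}k(s)$, the $\ell$-power torsion of $A$ is rational
over $K_s^{\sh}$ if and only if $\cA_Z[\ell^n]$ is constant for every $n$.
\end{lemma}

\begin{proof}
Since $S$ is normal, $\pi_*\cO_{S'}=\cO_S$, so $Z$ is connected. The scheme
$T=S'\times_S\Spec\cO_{S,s}^{\sh}$ is normal and integral, with function field
$K_s^{\sh}$. Hence a finite \'etale cover of $T$ splits if and only if its
generic fibre splits. Since $T$ is proper over a strictly henselian ring, the
cover also splits if and only if it splits over $Z$
\cite[Expos\'e~XII, \S5]{SGA4}.
\end{proof}

For a smooth curve $Z$, the first part of the next proposition is essentially
due to Oort \cite[Theorem~2.1]{Oort}; compare \cite[\S4]{Grothendieck}. We need
it for fibres which may be reducible and nonnormal.

\begin{proposition}\label{prop:constant}
Let $Z$ be a reduced connected proper scheme over an algebraically closed field
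$k$, and let $(\cB,\mu)$ be a polarized abelian scheme over $Z$. Suppose that
all the $\cB[\ell^n]$ are constant, for some prime
$\ell\neq\operatorname{char}k$.
\begin{enumerate}
\item There are an abelian variety $B$ over $k$ and an infinitesimal isogeny
$q\colon\cB\to B\times Z$. In characteristic zero, $q$ is an isomorphism.
\item Put $b=\operatorname{pr}_B\circ q$. A positive power of $\cL_\mu$ is the
pullback by $b$ of an ample line bundle on $B$.
\item Let $\gamma$ be a $k$-morphism from $\cB$ to a separated $k$-scheme of
finite type. If $\gamma$ is constant on the zero section, it is constant on
$b^{-1}(y)$ for every $y\in B(k)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\widetilde Z=\coprod Z_i$ be the normalization of $Z$. We first construct
the isogeny over each $Z_i$. Put $F=k(Z_i)$, and let $\tau\colon C_F\to\cB_F$ be
the $F/k$-trace. Its kernel is infinitesimal, and $\cB(F)/\tau C(k)$ is finitely
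generated by the Lang--\Neron{} theorem
\cite[Theorems~6.12 and~7.1]{Conrad}. The $\ell$-power torsion of $\cB_F$ is a
divisible subgroup of $\cB(F)$, so it lies in $\tau C(k)$. It is also Zariski
dense. Thus $\tau$ is an infinitesimal isogeny.

In characteristic zero, $\tau$ is an isomorphism. In characteristic $p$, an
iterated relative Frobenius of $C_F$ factors through $\tau$. In both cases we
obtain an infinitesimal isogeny $\cB_F\to(B_i)_F$, with $B_i$ defined over $k$.
It extends over the normal scheme $Z_i$, as does a quasi-inverse, and so gives
an isogeny
\[
  q_i\colon\cB_{Z_i}\longrightarrow B_i\times Z_i.
\]
The kernel is finite flat with a one-point generic fibre. It is therefore
irreducible and supported on the zero section. Hence $q_i$ is infinitesimal.

We next make the $B_i$ equal. Put $\Lambda=\varprojlim\cB[\ell^n](Z)$, and call
an abelian variety over $k$ \emph{marked} if its $\ell$-adic Tate module is
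identified with $\Lambda$. Every $\cB_z$ with $z\in Z(k)$ is marked. Since $Z_i$
is connected, $B_i$ has a marking which is preserved by all closed fibres of
$q_i$. Call two marked varieties equivalent if they admit marking-preserving
infinitesimal isogenies to a common third. Two quotients $C/E_1$ and $C/E_2$ by
infinitesimal subgroups both map to $C/(E_1+E_2)$. It follows that this is an
equivalence relation, and that finitely many equivalent varieties have a common
target. If the images of $Z_i$ and $Z_j$ meet at $z$, then $B_i$ and $B_j$ are
equivalent to $\cB_z$. As $Z$ is connected, all the $B_i$ are equivalent.
Composing with isogenies to a common target $B$, we obtain a marking-preserving
infinitesimal isogeny
\[
  \widetilde q\colon\cB_{\widetilde Z}\longrightarrow B\times\widetilde Z.
\]

To descend $\widetilde q$, view it as a morphism from $\widetilde Z$ to the
separated unramified $Z$-scheme $\underline{\Hom}_Z(\cB,B\times Z)$. Its
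schematic image $Z'$ is finite, unramified, and surjective over $Z$. A
homomorphism $\cB_z\to B$ is determined by its effect on Tate modules. Hence $Z'$
has exactly one point over each $z\in Z(k)$, and this fibre is $\Spec k$. By
Nakayama's lemma, $Z'\to Z$ is a closed immersion. It is an isomorphism because
$Z$ is reduced. Thus $\widetilde q$ descends to a homomorphism $q$. It is an
infinitesimal isogeny, since this can be checked on geometric fibres. This
proves (i).

Choose $n\geq1$ and an isogeny $r\colon B\times Z\to\cB$ with $rq=[n]$ and
$qr=[n]$. The polarization $r^\vee\mu r$ is constant, so it comes from a
polarization $\nu$ of $B$. By \eqref{eq:pullback},
\[
  \cL_\mu^{\otimes n^2}\simeq q^*r^*\cL_\mu\simeq b^*\cL_\nu,
\]
which proves (ii).

For (iii), note that $\gamma r$ contracts $\{0\}\times Z$. Since $Z$ is proper
with $\Gamma(Z,\cO_Z)=k$, and $B$ is connected, the rigidity lemma shows that
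$\gamma r$ contracts every $\{y\}\times Z$. The fibre $b^{-1}(ny)$ maps
homeomorphically to $Z$ and contains the section $r(\{y\}\times Z)$. The two
therefore have the same support. Finally, $[n]$ is surjective on $B(k)$.
\end{proof}

\subsection{The modification}

The next step is the usual closure of the graph of the moduli map, as in
\cite[\S4]{Grothendieck} and the proof of
\cite[Corollary~6.8]{KrishnamoorthyPal}.

\begin{proposition}\label{prop:modification}
If $A$ is unramified over $S$, there is an adapted modification
$\pi\colon S'\to S$. It can be chosen to be an isomorphism over every open subset
on which $A$ extends to an abelian scheme, and over a neighbourhood of every
point of residue characteristic zero.
\end{proposition}

\begin{proof}
Let $M$ be the coarse moduli scheme of $g$-dimensional abelian varieties with a
polarization of degree $\deg\lambda$. It is separated and of finite type over
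$\mathbf Z$. For large $n$, the fine moduli scheme $M_n$ with level $n$
structure is finite over $M[1/n]$ \cite[Theorems~7.9 and~7.10]{GIT}. Let $S'$ be
the normalization of the closure of the point $\Spec K\to S\times M$ defined by
$(A,\lambda)$. By excellence, $S'$ is finite over $S\times M$. The projection
$\pi$ is birational, and it is an isomorphism wherever $A$ extends to an abelian
scheme.

To prove that $\pi$ is proper, it suffices to lift every $\Spec V\to S$ which
induces the identity on $K$, where $V$ is a discrete valuation ring with fraction
field $K$ \cite[Tag~0208]{Stacks}. Let $s$ be the centre of $V$. The map
$\cO_{S,s}\to V$ extends to strict henselizations and gives a $K$-embedding
$K_s^{\sh}\subset\Frac(V^{\sh})$. Hence $A$ has good reduction over $V$
\cite[\S7.4, Theorem~5]{BLR}. The polarization extends as well, and the
resulting map $\Spec V\to M$ gives the lift.

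Let $z\in S'$. Choose a prime $\ell$ witnessing that $A$ is unramified at
$\pi(z)$, and let $n$ be a large power of $\ell$. There is a connected \'etale
neighbourhood $T$ of $z$ on which $\ell$ is invertible and over whose function
field $A[n]$ is constant. A level structure is then a generic section of the
finite morphism $T\times_MM_n\to T$. It extends because $T$ is normal. Thus
$(A,\lambda)$ extends \'etale locally on $S'$. Extensions over normal schemes are
unique, so these local extensions carry a descent datum. It is effective because
it preserves the ample bundle $\cL_\lambda$. Hence $\pi$ is adapted.

Finally, let $\bar s=\Spec k$ have characteristic zero, and put
$Z=(S'_{\bar s})_{\red}$. By \cref{lem:torsion,prop:constant}, the abelian scheme
$\cA_Z$ is constant, and by rigidity so is its polarization. The finite morphism
$Z\to M_k$ is therefore constant, so $Z$ is a point. By Zariski's main theorem,
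$\pi$ is an isomorphism over a neighbourhood of $s$.
\end{proof}

\subsection{The contraction}

\begin{theorem}\label{thm:existence}
If $A$ is unramified over $S$, it has a projective topologically abelian model.
Conversely, if $A$ has a topologically abelian model, then its $\ell$-power
torsion is rational over $K_s^{\sh}$ for every $s\in S$ and every
$\ell\neq\operatorname{char}k(s)$.
\end{theorem}

\begin{proof}
Take $\pi$ from \cref{prop:modification}, and put $\cL=\cL_\lambda$ on $\cA$. We
apply \cref{thm:semiample} to the proper morphism $h=\pi f\colon\cA\to S$. Since
$\pi_{\mathbf Q}$ is an isomorphism, $\cL|_{\cA_{\mathbf Q}}$ is ample over
$S_{\mathbf Q}$. Let $s$ have positive residue characteristic. The reduced
geometric fibre of $h$ at $s$ is $\cA_Z$, where $Z=(S'_{\bar s})_{\red}$, and
$\cL$ is semiample there by \cref{lem:torsion} and \cref{prop:constant}(ii).
Semiampleness descends along field extensions, and in positive characteristic it
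can be checked on the reduced subscheme \cite[Lemma~1.4]{Keel}. Hence $\cL$ is
semiample on $h^{-1}(s)$. It follows that $\cL$ is semiample over $S$.

Choose $m$ such that $\cL^{\otimes m}$ is relatively globally generated, and form
the Stein factorization
\[
  \cA\xrightarrow{\ c\ }P\longrightarrow\mathbf P(h_*\cL^{\otimes m}).
\]
Then $P$ is normal, integral, and projective over $S$. The morphism $c$ is
surjective with geometrically connected fibres, and $\cL^{\otimes m}$ is the
pullback of an $S$-ample bundle on $P$. Since $\cL$ is ample on $A$, the generic
fibre of $c$ is an isomorphism. Since $e^*\cL$ is trivial, $ce$ contracts the
connected fibres of $\pi$. As $\pi_*\cO_{S'}=\cO_S$, it factors through a section
of $P$ \cite[II, 8.11.1]{EGA}.

Now let $\bar s=\Spec k$ be any geometric point of $S$. We compare the morphisms
\[
  c\colon\cA_Z\longrightarrow P_{\bar s},
  \qquad
  b\colon\cA_Z\longrightarrow B,
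\]
the second of which comes from \cref{prop:constant}. Both have connected proper
fibres, and a power of $\cL$ is the pullback of an ample bundle under each. Hence
each is constant on the closed fibres of the other, and they have the same fibres
on $k$-points. Every fibre of $b$ maps bijectively to $Z(k)$. Therefore
\[
  u\colon\cA_Z(k)\longrightarrow P_{\bar s}(k)\times Z(k)
\]
is bijective, and $P$ is topologically abelian.

Conversely, let $P$ be a topologically abelian model. The morphism $\cA_Z\to Z$
is a finite universal homeomorphism to $P_{\bar s}\times Z$ followed by the
projection. By topological invariance of \'etale cohomology and proper base
change, $R^1f_*(\mathbf Z/\ell^n)$ is constant on $Z$. Its dual is
$\cA_Z[\ell^n]$, so \cref{lem:torsion} applies.
\end{proof}

\subsection{The universal property}

\begin{proposition}\label{prop:universal}
Let $P$ be a topologically abelian model, with $c\colon\cA\to P$ as in
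\cref{def:model}. Let $Y$ be separated and of finite type over $S$, and let
$\gamma\colon\cA\to Y$ be an $S$-morphism such that $\gamma e$ factors through a
section of $Y\to S$. Then $\gamma$ factors uniquely through $c$.
\end{proposition}

\begin{proof}
Fix a geometric point $\bar s=\Spec k$ of $S$. By
\cref{thm:existence,lem:torsion}, we may apply \cref{prop:constant} to $\cA_Z$.
Because the origin extends to a section of $P$, the morphism $c$ contracts the
zero section of $\cA_Z$. The same holds for $\gamma$. Hence both are constant on
the closed fibres of $b$. On $k$-points, the fibres of $b$ and of $c$ all map
bijectively to $Z(k)$, so they coincide. Thus $\gamma$ is constant on every
geometric fibre of $c$. Since $c$ is proper and birational and $P$ is normal,
$c_*\cO_{\cA}=\cO_P$. The factorization follows from \cite[II, 8.11.1]{EGA}.
\end{proof}

\begin{corollary}\label{cor:functorial}
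A homomorphism of unramified abelian varieties extends uniquely to a morphism of
their topologically abelian models. In particular, the model $P$ is unique. It is
an abelian scheme over a big open subset of $S$, and all its geometric fibres are
irreducible of dimension $g$.
\end{corollary}

\begin{proof}
Extend the homomorphism to the abelian schemes over a common adapted
modification, and apply \cref{prop:universal}. By uniqueness, $P$ agrees with
$\cA$ over the open subset where $\pi$ is an isomorphism. This subset is big
because $S$ is normal. Each geometric fibre of $P$ is homeomorphic under $u$ to a
fibre of $\cA$.
\end{proof}

\begin{proof}[Proof of \cref{thm:intro-criterion}]
This follows from \cref{thm:existence,cor:functorial}.
\end{proof}

\section{The group law}\label{sec:group-law}

\subsection{Products}

\begin{proposition}\label{prop:group-law}
Let $P$ be the topologically abelian model of an unramified abelian variety $A$.
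\begin{enumerate}
\item If $P$ is flat over $S$, the group law of $A$ extends to $P$.
\item If $S$ has characteristic $p$, the group law extends to the perfection of
$P$, viewed as a scheme over the perfection of $S$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P_n$ be the topologically abelian model of $A^n$, and let $P^n$ be the
$n$-fold fibre product over $S$. By \cref{cor:functorial}, the addition, the
inverse, and the projections extend to morphisms
\[
  P_2\longrightarrow P,\qquad P\longrightarrow P,\qquad
  \nu_n\colon P_n\longrightarrow P^n.
\]
Over a common adapted modification, both $\cA^n\to(P_n)_{S'}$ and
$\cA^n\to(P^n)_{S'}$ are bijective on geometric points. Hence so is $\nu_n$, which
is therefore a finite universal homeomorphism.

If $P$ is flat, then $P^n$ is flat with integral generic fibre, so it is integral.
It is normal by \cref{lem:depth}. Thus the finite birational morphism $\nu_n$ is
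an isomorphism. In characteristic $p$, the morphism $\nu_n$ always becomes an
isomorphism after perfection \cite[Lemma~3.8]{BhattScholze}. In either case we
obtain an addition map. The group axioms are identities between morphisms from
integral schemes to a separated scheme, and they hold generically.
\end{proof}

\subsection{Extension of homomorphisms}

We adapt the graph argument of \cite[Chapter~I, Proposition~2.7]{FaltingsChai} to
group schemes which need not be smooth.

\begin{proposition}\label{prop:hom}
Let $T$ be a normal integral scheme, and let $N$ and $N'$ be proper flat group
schemes over $T$.
\begin{enumerate}
\item If $U\subset T$ is big, every homomorphism $N_U\to N'_U$ extends uniquely
over $T$.
\item If $N$ is an abelian scheme over a big open subset, every homomorphism from
the generic fibre of $N$ to that of $N'$ extends uniquely over $T$.
\end{enumerate}
\end{proposition}

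\begin{proof}
By schematic density, an extension is unique and is automatically a homomorphism.
For (i), put $G=N\times_TN'$ and let $\Gamma\subset G$ be the schematic closure of
the graph. The projection $\theta\colon\Gamma\to N$ is proper and is an
isomorphism over $U$. It suffices to prove that $\theta$ is quasi-finite. Indeed,
it is then finite, and \cref{lem:depth} gives
\[
  \cO_N\subset\theta_*\cO_\Gamma\subset j_*\cO_{N_U}=\cO_N.
\]

Formation of $\Gamma$ commutes with flat base change. We may thus assume that $T$
is strictly henselian, and consider only its closed point $t$, which we may
suppose lies outside $U$. Let $F$ be the function field of $T$, let $k$ be an
algebraic closure of $k(t)$, and choose a prime $\ell$ invertible on $T$. Put
$C=(\Gamma_F)_{\ab}$, and choose $m\geq1$ with $m\Gamma_F\subset C$.

The groups $G[\ell^n]$ and $N[\ell^n]$ are constant. Hence the $\ell$-power
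torsion of $C$ extends to a subgroup
\[
  \Theta\subset G(T),\qquad
  \Theta\simeq(\mathbf Q_\ell/\mathbf Z_\ell)^{2\dim C}.
\]
It injects into $N(F)$, and therefore into $N(k)$. Let $D\subset G_k$ be the
reduced Zariski closure of $\Theta$.

Let $x$ be a point of $\Gamma$ over $t$. Since $\Gamma_F$ is dense in $\Gamma$,
there are a discrete valuation ring $V$ and a morphism $\xi\colon\Spec V\to\Gamma$
taking the closed point to $x$ and the generic point into $\Gamma_F$
\cite[II, 7.1.7]{EGA}. Let $k'\supset k$ be an algebraic closure of the residue
field of $V$. The closure $\overline C$ of $C_{\Frac(V)}$ in $G_V$ is a proper flat
subgroup scheme. Its geometric special fibre has dimension $\dim C$, and it is
connected by Zariski's connectedness theorem. Thus $(\overline C_{k'})_{\red}$ is
an abelian variety of dimension $\dim C$ containing $\Theta$. Counting points of
order dividing $\ell^n$ shows that $\Theta$ is all of its $\ell$-power torsion.
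Consequently
\[
  (\overline C_{k'})_{\red}=D_{k'}.
\]
Since $m\xi\in\overline C(V)$, the point of $G_k$ over $x$ lies in $[m]^{-1}(D)$.

We have shown that $\Gamma_k\subset[m]^{-1}(D)$ as sets, and that $D$ is an abelian
variety with $\ell$-power torsion $\Theta$. The kernel of $D\to N_k$ has no point
of order $\ell$, so it is finite. As $G_k[m]$ is finite, the homomorphism
$[m]^{-1}(D)\to N_k$ also has finite kernel. This proves (i).

For (ii), let $V$ be the local ring of a point of codimension one. The image of the
given homomorphism is an abelian variety $C$, and its closure
$\overline C\subset N'_V$ is a proper flat group scheme. The abelian scheme $N_V$
maps to the \Neron{} model of $C$, which maps to $\overline C$ by
\cref{thm:DN}(i). These local extensions spread out and glue over a big open
subset. Now apply (i).
\end{proof}

\subsection{The normalization of a quasiabelian model}

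\begin{proposition}\label{prop:normalization}
Let $N$ be a proper flat $S$-group scheme with generic fibre $A$. Then $A$ is
unramified over $S$, and its topologically abelian model is the normalization of
$N$.
\end{proposition}

\begin{proof}
The first assertion follows from \cref{lem:standard}(ii). By \cref{prop:hom}(ii),
applied over $S'$, the identity of $A$ extends to a homomorphism
$v\colon\cA\to N_{S'}$. Wherever a prime $\ell$ is invertible, $v$ is an
isomorphism on $\ell$-torsion, since it is so generically and both groups are finite
\'etale. Hence $v$ is quasi-finite. By \cref{prop:universal}, it factors as
\[
  \cA\xrightarrow{\ u\ }P_{S'}\longrightarrow N_{S'},
\]
where the second map comes from a morphism $P\to N$. As $u$ and $\pi$ are
surjective, $P\to N$ is quasi-finite. It is thus a finite birational morphism from a
normal scheme to the integral scheme $N$.
\end{proof}

\section{The purity theorem}\label{sec:purity}

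\begin{proposition}\label{prop:flat}
Let $P$ be a topologically abelian model over a normal integral excellent scheme
$S$. If $\cO_{S,s}$ is regular of dimension at most two, then $P$ is a flat group
scheme over a neighbourhood of $s$.
\end{proposition}

\begin{proof}
By \cref{cor:functorial}, we may assume that $R=\cO_{S,s}$ has dimension two. The
fibre $P_s$ is irreducible of dimension $g$. By the dimension formula
\cite[IV, 5.6.5]{EGA}, its generic point has codimension $2+g-g=2$ in $P$.

Let $x,y$ be regular parameters of $R$, and let $w\in P_s$. The ring $\cO_{P,w}$ is a
normal domain, so the associated primes of $\cO_{P,w}/(x)$ have height one. None of
them contains $y$, because $P_s$ has codimension two. Hence $x,y$ is a regular
sequence in $\cO_{P,w}$, and the Koszul complex gives
$\operatorname{Tor}_1^R(k(s),\cO_{P,w})=0$. By the local flatness criterion, $P$ is
flat at $w$. The flat locus is open and $P$ is proper, so $P$ is flat over a
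neighbourhood of $s$. It is a group scheme there by \cref{prop:group-law}.
\end{proof}

\begin{proof}[Proof of \cref{thm:intro-surface}]
Condition (ii) implies (i) by the criterion over a discrete valuation ring. The
converse is Zariski--Nagata purity \cite[Expos\'e~X, \S3]{SGA1}, applied to
$A[\ell^n]$ over $\cO_{S,s}$. \Cref{thm:existence,prop:flat} show that (ii) implies
(iii), with a normal projective model. The remaining assertions follow from
\cref{prop:normalization}.
\end{proof}

We now treat arbitrary proper flat group schemes. The finite map $\rho$ below is
constructed as in \cite[Theorem~5.2]{DhillonNasserden}, where the base is a discrete
valuation ring.

\begin{theorem}\label{thm:local-purity}
Let $S$ be the spectrum of an excellent regular local ring of dimension two, and let
$U$ be its punctured spectrum. Every proper flat group scheme $N$ over $U$ extends to
a projective flat group scheme over $S$.
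\end{theorem}

\begin{proof}
The scheme $U$ is a connected Dedekind scheme. Put $A=(N_K)_{\ab}$, and let $N_1$ be
its closure in $N$. This is a proper flat subgroup scheme. By \cref{thm:DN}(i), $A$
extends to an abelian scheme $\cA$ over $U$, and there is a finite homomorphism
$N_1\to\cA^\vee$. Choose $m\geq1$ with $mN_K\subset A$. Since $N_K$ is schematically
dense in $N$, the map $[m]_N$ factors through $N_1$. By \cref{lem:standard}, the
composite
\[
  \rho\colon N\xrightarrow{\ [m]\ }N_1\longrightarrow\cA^\vee
\]
is finite and faithfully flat.

Let $P$ be the normal flat group model of $A^\vee$ given by
\cref{thm:intro-surface}. Then $P_U=\cA^\vee$, and the complement of
$j\colon P_U\to P$ has codimension two. The direct image of a vector bundle from a big
open subset of a normal scheme is coherent. Hence
\[
  \overline N:=\Spec_P\bigl(j_*\rho_*\cO_N\bigr)
\]
is finite over $P$. It is thus projective over $S$, and it restricts to $N$ over $U$.

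We check flatness. Let $x,y$ be regular parameters on $S$, and let $W\subset P$ be an
affine open subset. The coordinate ring of $\overline N$ over $W$ is
$H=\Gamma(Y,\cO_Y)$, where $Y=\rho^{-1}(W_U)$ is flat over $U$. Hence $x$ is a
nonzerodivisor on $H$, and $H/xH$ embeds in $\Gamma(Y,\cO_Y/x\cO_Y)$. The element $y$
acts invertibly on the latter, because $x$ and $y$ have no common zero on $U$. So $y$ is
a nonzerodivisor on $H/xH$. As in \cref{prop:flat}, it follows that $\overline N$ is
flat over $S$.

Finally, let $X$ be flat and of finite type over $S$, with an $S$-morphism $X\to P$.
Since $\overline N\to P$ is affine, \cref{lem:depth} shows that every lift $X_U\to N$
extends uniquely to a lift $X\to\overline N$. Apply this to
$X=\overline N\times_S\overline N$, $X=\overline N$, and $X=S$, using the addition,
inverse, and zero section of $P$. We obtain extensions of the group operations of $N$,
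and the axioms hold by schematic density.
\end{proof}

\begin{proof}[Proof of \cref{thm:intro-purity}]
Full faithfulness is \cref{prop:hom}(i). The complement of $U$ is a finite set of closed
points. At each of them, \cref{thm:local-purity} gives an extension over the local ring.
This extension spreads out to a neighbourhood, together with its identification with the
given group scheme over $U$ \cite[IV, \S\S8 and~11.2]{EGA}. Gluing proves essential
surjectivity.
\end{proof}

\begin{proof}[Proof of \cref{thm:intro-stack}]
Let $\cA$ be an abelian scheme over $U$, let $Q$ be the proper flat extension of
$\cA^\vee$, and put $\cX=\Dual Q$. This is functorial in $\cA$, and
$\cX_U\simeq\cA^{\vee\vee}\simeq\cA$. By \cref{thm:DN}(ii), $\cX$ is algebraic, proper,
flat, and finitely presented, with finite diagonal.

It remains to show that the geometric fibres are smooth. Put $B=(Q_{\bar s})_{\ab}$. By
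\cref{lem:standard}, multiplication by a suitable integer gives an exact sequence
$0\to E\to Q_{\bar s}\to B\to0$ with $E$ finite. Hence
$\cX_{\bar s}\simeq[B^\vee/E^{\mathrm D}]$ by \eqref{eq:quotient}. This stack has a
finite faithfully flat cover by $B^\vee$. Regularity descends along such covers, so
$\cX_{\bar s}$ is smooth.
\end{proof}

\section{Further applications}\label{sec:applications}

Although a topologically abelian model need not be smooth, it has the \Neron{} mapping
property for regular test schemes.

\begin{corollary}\label{cor:neron}
Let $P$ be the topologically abelian model of $A$ over a normal integral excellent scheme
$S$. If $T$ is a regular integral scheme dominating $S$, with function field $F$, then
$P(T)=A(F)$.
\end{corollary}

\begin{proof}
Each geometric fibre $P_{\bar s}$ is the target of a finite universal homeomorphism from
an abelian variety. A morphism $\mathbf P^1\to P_{\bar s}$ lifts to this abelian variety
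after a purely inseparable cover $\mathbf P^1\to\mathbf P^1$, so it is constant. Thus the
geometric fibres of $P_T\to T$ contain no rational curves. Over a regular base, every
rational section of a proper morphism with this property extends; see
\cite[Proposition~6.2]{GLL} or \cite[Lemma~2.1]{Zong}.
\end{proof}

\begin{corollary}\label{cor:albanese}
Let $S$ be a regular integral excellent scheme of dimension two. Let $X\to S$ be smooth
and proper, with geometrically connected fibres and a section. The Albanese variety $A$ of
$X_K$ extends to a normal projective flat group scheme $P$, and the pointed Albanese map
extends to $X\to P$. Every pointed morphism from $X$ to a proper flat group scheme $N$
factors through a unique homomorphism $P\to N$.
\end{corollary}

\begin{proof}
The representation $V_\ell A$ is dual to $H^1(X_{\overline K},\mathbf Q_\ell)$. Hence $A$
is unramified by smooth and proper base change, and \cref{thm:intro-surface} gives $P$. The
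Albanese map extends by \cref{cor:neron}. Since $\Gamma(X_K,\cO)=K$, a pointed morphism
$X_K\to N_K$ lands in $(N_K)_{\ab}$. It therefore factors through a unique homomorphism
$A\to N_K$, which extends by \cref{prop:hom}(ii).
\end{proof}

\section{Arithmetic consequences}\label{sec:arithmetic}

Let $(R,\mathfrak m)$ be an excellent regular local ring of dimension two and residue
characteristic $p>0$, with closed point $s$ and punctured spectrum $U$. Let $\cA$ be an
abelian scheme over $U$, and let $P$ be its proper flat extension. The reduced fibre
$(P_{\bar s})_{\red}$ is an abelian variety, and
\[
  C(\cA):=P_{\bar s}/(P_{\bar s})_{\red}
\]
is a finite connected group scheme. By uniqueness of $P$, it is trivial exactly when $\cA$
extends to an abelian scheme.

\begin{corollary}\label{cor:traits}
Let $V$ be a discrete valuation ring, and let $\Spec V\to\Spec R$ take the closed point to
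$s$ and the generic point into $U$. Then $\cA_{\Frac(V)}$ has good reduction. Its geometric
reduction maps to $(P_{\bar s})_{\red}$ by an infinitesimal isogeny of degree
$\operatorname{rk}C(\cA)$, where $\bar s$ is the geometric closed point of $\Spec V$.
\end{corollary}

\begin{proof}
Choose an adapted modification which is an isomorphism over $U$, and lift $\Spec V$ to it.
The pullback of $u$ is a finite universal homeomorphism from an abelian scheme to $P_V$, and
it is the identity on generic fibres. It is therefore the normalization of $P_V$, and its
special fibre gives the isogeny. The degree is computed in
\cite[Theorem~3.16]{DhillonNasserden}.
\end{proof}

Thus the reductions along different curves through $s$ have a canonical common quotient, and
the degree of the quotient map does not depend on the curve.

\begin{proposition}\label{prop:bound}
Suppose that $R$ has mixed characteristic. There is an integer $a\geq0$, depending only on
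$R$, such that $p^a$ annihilates $C(\cA)$ for every abelian scheme $\cA$ over $U$. If
$p\notin\mathfrak m^{p-1}$, one may take $a=0$.
\end{proposition}

\begin{proof}
Let $d$ be the $\mathfrak m$-adic order of $p$. The residue field of $R^{\sh}$ is infinite,
so there is a regular parameter $t\in R^{\sh}$ whose initial form does not divide that of
$p$. Then $V=R^{\sh}/(t)$ is a discrete valuation ring of mixed characteristic and absolute
ramification index $d$. The proper flat group scheme $P_V$ has abelian generic fibre.

By \cite[Proposition~8.5]{DhillonNasserden}, there is an $a$, depending only on $V$, such
that $[p^a]$ on any such group scheme factors through its abelian normalization. Hence
$[p^a]$ maps $P_{\bar s}$ into its reduced subgroup. If $d<p-1$, then $P_V$ is an abelian
scheme by \cite[Theorem~8.3]{DhillonNasserden}, so $C(\cA)=0$.
\end{proof}

The last assertion is contained in \cite[Corollary~4]{VasiuZink}, which also allows $d=p-1$.
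The first assertion applies however ramified $R$ is.

\begin{remark}
Let $S$ be a connected smooth scheme over the ring of integers of a $p$-adic field. Consider
an abelian scheme on its generic fibre which has good reduction at all integral points.
Cadoret and Tamagawa show that its prime-to-$p$ Tate modules are unramified over $S$, and
deduce that it extends to an abelian scheme if the ramification index is at most $p-1$. Gatine
shows that this bound is optimal; see \cite[\S1]{Gatine} for both results. For every
ramification index, \cref{thm:intro-criterion} gives a topologically abelian model over $S$.
If $S$ is a relative curve, we obtain both a proper flat group scheme and a smooth proper
group stack.
\end{remark}

\section{Examples and final remarks}\label{sec:examples}

Let $E$ be a supersingular elliptic curve over an algebraically closed field $k$ of
characteristic $p$. For $d\geq2$, put $B=E^d$ and $B'=B/\alpha_p^d$. Each line in $k^d$
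defines a copy of $\alpha_p$ in $\alpha_p^d$. The quotients of $B$ by these subgroups form an
abelian scheme $\cB$ over $\mathbf P^{d-1}$; for $d=2$ it is the pencil of
\cite{MoretBaillyPencils}. The kernel of $\cB\to B'\times\mathbf P^{d-1}$ is the Frobenius
kernel of the vector group with Lie algebra
\[
  \cV=\cO^d/\cO(-1).
\]

\begin{example}\label{ex:plane}
Take $d=2$, let $S=\Spec k[x_1,x_2]$, and let $\cA$ be the pullback of $\cB$ to
$U=S\setminus\{0\}$. Push out the extension $0\to\alpha_p^2\to B_S\to B'_S\to0$ along
\[
  \alpha_p^2\longrightarrow\alpha_p,\qquad(a_1,a_2)\longmapsto x_2a_1-x_1a_2.
\]
The result is a proper flat group scheme $P$ with $P_U=\cA$. Its fibre at the origin is
$\alpha_p\times B'$, so $\cA$ has no abelian extension. The blow-up of the origin is adapted,
and $c$ maps each member of the exceptional pencil onto $B'$ with degree $p$. The quotient
$[B_S/\alpha_p]$, for the homomorphism $a\mapsto(x_1a,x_2a)$, is a smooth proper stack
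extending $\cA$.
\end{example}

\begin{example}\label{ex:threefold}
Take $d=3$, let $S=\Spec k[x_1,x_2,x_3]$, and let $\cA$ be the pullback of $\cB$ to
$U=S\setminus\{0\}$. We claim that $\cA$ does not extend to a proper flat group scheme $Q$
over $S$.

Suppose that it does. The isogeny $\rho\colon\cA\to B'_U$ satisfies $\sigma\rho=[p]$ for some
$\sigma\colon B'_U\to\cA$. Both maps extend over $S$ by \cref{prop:hom}. By
\cref{lem:standard}, $Q\to B'_S$ is then finite flat, so its kernel $F$ is finite flat over
$S$. Thus $\cO_F=j_*\cO_{F_U}$ is a locally free $\cO_S$-module. The algebra $\cO_{F_U}$ is the
quotient of $\operatorname{Sym}(\cV_U^\vee)$ by the $p$-th powers of linear forms. It has
$\cV_U^\vee$ as a direct summand, so
\[
  j_*\cV_U^\vee=\Ker\bigl(\cO_S^3\xrightarrow{(x_1,x_2,x_3)}\cO_S\bigr)
\]
is locally free. This is impossible, since the residue field at the origin has projective
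dimension three.

Hence \cref{thm:intro-purity} fails for regular threefolds. The generic fibre of $\cA$ is
unramified, because it has an infinitesimal isogeny to $B'_K$. Its topologically abelian model
exists, but by \cref{prop:group-law} it is not flat over the origin.
\end{example}

\begin{example}\label{ex:cone}
Take $d=2$, and let $S$ be the affine cone over the rational normal curve of degree $n\geq2$.
Let $\cA$ be the pullback of $\cB$ to the complement $U$ of the vertex. Here
$\cV\simeq\cO(1)$, and its pullback generates the local class group $\mathbf Z/n$ of the vertex.
Hence $j_*\cV_U^\vee$ is not locally free. The argument of \cref{ex:threefold} shows that $\cA$
has no proper flat group extension. Regularity in \cref{thm:intro-purity} therefore cannot be
weakened to normality, even for unramified abelian varieties.
\end{example}

\begin{thebibliography}{MFK94}

\bibitem[BS17]{BhattScholze}
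B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian},
Invent. Math. \textbf{209} (2017), 329--423.

\bibitem[BLR90]{BLR}
S. Bosch, W. L\"utkebohmert, and M. Raynaud, \emph{N\'eron Models},
Springer-Verlag, Berlin, 1990.

\bibitem[Bro21]{Brochard}
S. Brochard, \emph{Duality for commutative group stacks},
Int. Math. Res. Not. IMRN (2021), no.~3, 2321--2388.

\bibitem[CT20]{CasciniTanaka}
P. Cascini and H. Tanaka, \emph{Relative semi-ampleness in positive characteristic},
Proc. Lond. Math. Soc. (3) \textbf{121} (2020), 617--655.

\bibitem[Con06]{Conrad}
B. Conrad, \emph{Chow's $K/k$-image and $K/k$-trace, and the Lang--N\'eron theorem},
Enseign. Math. (2) \textbf{52} (2006), 37--108.

\bibitem[dJO97]{deJongOort}
A.~J. de Jong and F. Oort, \emph{On extending families of curves},
J. Algebraic Geom. \textbf{6} (1997), 545--562.

\bibitem[DN26]{DhillonNasserden}
A. Dhillon and B. Nasserden,
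\emph{Finite extensions of abelian schemes and duality for commutative group stacks},
arXiv:2609.02826, 2026.

\bibitem[EGA]{EGA}
A. Grothendieck and J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique},
Publ. Math. Inst. Hautes \'Etudes Sci., 1960--1967.

\bibitem[FS08]{FakhruddinSrinivas}
N. Fakhruddin and V. Srinivas, \emph{A topological property of quasireductive group schemes},
Algebra Number Theory \textbf{2} (2008), 121--134.

\bibitem[FC90]{FaltingsChai}
G. Faltings and C.-L. Chai, \emph{Degeneration of Abelian Varieties},
Springer-Verlag, Berlin, 1990.

\bibitem[GLL15]{GLL}
O. Gabber, Q. Liu, and D. Lorenzini,
\emph{Hypersurfaces in projective schemes and a moving lemma},
Duke Math. J. \textbf{164} (2015), 1187--1270.

\bibitem[GV21]{GabberVasiu}
O. Gabber and A. Vasiu,
\emph{Purity for Barsotti--Tate groups in some mixed characteristic situations},
Algebr. Geom. \textbf{8} (2021), 490--517.

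\bibitem[Gat26]{Gatine}
F. Gatine, \emph{Pointwise to global good reduction problems}, arXiv:2610.36291, 2026.

\bibitem[Gro66]{Grothendieck}
A. Grothendieck, \emph{Un th\'eor\`eme sur les homomorphismes de sch\'emas ab\'eliens},
Invent. Math. \textbf{2} (1966), 59--78.

\bibitem[Kee99]{Keel}
S. Keel, \emph{Basepoint freeness for nef and big line bundles in positive characteristic},
Ann. of Math. (2) \textbf{149} (1999), 253--286.

\bibitem[KP18]{KrishnamoorthyPal}
R. Krishnamoorthy and A. P\'al, \emph{Rank $2$ local systems and abelian varieties},
arXiv:1809.02106.

\bibitem[MB81]{MoretBaillyPencils}
L. Moret-Bailly, \emph{Familles de courbes et de vari\'et\'es ab\'eliennes sur $\mathbf P^1$},
Ast\'erisque \textbf{86} (1981), 109--140.

\bibitem[MB85]{MoretBaillyPurity}
L. Moret-Bailly, \emph{Un th\'eor\`eme de puret\'e pour les familles de courbes lisses},
C. R. Acad. Sci. Paris S\'er. I Math. \textbf{300} (1985), 489--492.

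\bibitem[MFK94]{GIT}
D. Mumford, J. Fogarty, and F. Kirwan, \emph{Geometric Invariant Theory},
3rd ed., Springer-Verlag, Berlin, 1994.

\bibitem[Oor74]{Oort}
F. Oort, \emph{Subvarieties of moduli spaces}, Invent. Math. \textbf{24} (1974), 95--119.

\bibitem[Ray70]{Raynaud}
M. Raynaud, \emph{Faisceaux amples sur les sch\'emas en groupes et les espaces homog\`enes},
Lecture Notes in Math., vol.~119, Springer-Verlag, 1970.

\bibitem[ST68]{SerreTate}
J.-P. Serre and J. Tate, \emph{Good reduction of abelian varieties},
Ann. of Math. (2) \textbf{88} (1968), 492--517.

\bibitem[SGA1]{SGA1}
A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental},
Lecture Notes in Math., vol.~224, Springer-Verlag, 1971.

\bibitem[SGA3]{SGA3}
M. Demazure and A. Grothendieck (eds.), \emph{Sch\'emas en groupes, Tome~I},
Documents Math\'ematiques, vol.~7, Soc. Math. France, 2011.

\bibitem[SGA4]{SGA4}
M. Artin, A. Grothendieck, and J.-L. Verdier (eds.),
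\emph{Th\'eorie des topos et cohomologie \'etale des sch\'emas, Tome~3},
Lecture Notes in Math., vol.~305, Springer-Verlag, 1973.

\bibitem[Sta]{Stacks}
The Stacks Project Authors, \emph{Stacks Project}, \url{https://stacks.math.columbia.edu}.

\bibitem[Vas04]{Vasiu}
A. Vasiu, \emph{A purity theorem for abelian schemes},
Michigan Math. J. \textbf{52} (2004), 71--81.

\bibitem[VZ10]{VasiuZink}
A. Vasiu and T. Zink,
\emph{Purity results for $p$-divisible groups and abelian schemes over regular bases of mixed
characteristic}, Doc. Math. \textbf{15} (2010), 571--599.

\bibitem[Wit21]{Witaszek}
J. Witaszek, \emph{Relative semiampleness in mixed characteristic}, arXiv:2106.06088.

\bibitem[Zon14]{Zong}
Y. Zong, \emph{Almost non-degenerate abelian fibrations}, arXiv:1406.5956.

\end{thebibliography}
\end{document}
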